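\documentclass[11pt,reqno]{amsart}
\usepackage[a4paper,hmargin=2.7cm,vmargin=3.3cm]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumerate}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\N}{\mathbb{N}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\PP}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\eps}{\varepsilon}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cG}{\mathcal{G}}
\newcommand{\cI}{\mathcal{I}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\TL}{\dot{\mathbf{F}}^{\alpha}_{p,q}}
\newcommand{\step}[1]{\medskip\noindent\textbf{Step #1.}}
\DeclareMathOperator{\supp}{supp}
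\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}

\title[Dimension-free anisotropic maximal inequalities]{Anisotropic maximal functions with bounds independent of the dilation and the dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper proves maximal inequalities for anisotropic dilations with constants that depend neither on the dilation nor on the dimension. For an unconditional convex body and any increasing family of diagonal dilations, such a bound holds on $L^p$ for all $p>1$. It holds for $p\ge2$ whenever the body is invariant under the reflections in the eigenspaces of the dilations. For general symmetric bodies it fails for every finite $p$. For arbitrary nested ellipsoids, we obtain the Fefferman-Stein inequality and, for $d\ge3$, the spherical maximal theorem in its sharp range, again with universal constants. This applies to every expansive matrix and gives a uniform maximal characterization of anisotropic Triebel-Lizorkin spaces.
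\end{abstract}

\maketitle

\section{Introduction}

Let $\cK$ be a family of convex bodies in $\R^d$ that are symmetric about the origin. Its centered maximal operator is
\[
 \cM_{\cK}f(x):=\sup_{K\in\cK}\frac1{|K|}\int_K|f(x+y)|\,dy .
\]
Suppose that $A\in\mathrm{GL}(d,\R)$ is expansive, so that its spectrum lies outside the closed unit disc. For $\cK=\{A^jK:j\in\Z\}$ with $K\subset AK$, the operator $\cM_\cK$ is the basic tool of the anisotropic theory of Calder\'on and Torchinsky \cite{CT}, Stein and Wainger \cite{SW}, and Bownik \cite{Bow}. In particular, Koppensteiner, van Velthoven and Voigtlaender \cite{KVV} base their maximal and wavelet characterizations of Triebel-Lizorkin spaces on a vector-valued inequality for its uncentered version \cite[Theorem~3.2]{KVV}. That inequality comes from the theory of spaces of homogeneous type, and its constant depends on $A$ and $d$.

For \emph{isotropic} families $\cK=\{tK:t>0\}$, the dependence on $d$ can often be removed. Stein \cite{St82,SS} did so for Euclidean balls and all $p>1$, and Bourgain \cite{B1} for all symmetric convex bodies and $p\ge2$. The latter range was extended to $p>3/2$ by Bourgain \cite{B2} and Carbery \cite{Ca}. The full range $p>1$ is due to M\"uller \cite{Mu} for $\ell^q$-balls with $q<\infty$, to Bourgain \cite{B3} for cubes, and to Mirek, Niksi\'nski, Szarek and Wr\'obel \cite{MNSW} for all unconditional convex bodies. Wang and Nie \cite{WN1,WN2} have studied dimension-free bounds for non-isotropic dilations, but we know of no earlier result that is uniform over all anisotropies.

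The aim of this paper is to obtain such uniform results, and to show that they require a symmetry assumption which has no counterpart in the isotropic theory.

\subsection{Convex bodies}

Fix a decomposition $\R^d=V_1\oplus\dots\oplus V_m$ and write $x=x_1+\dots+x_m$ accordingly. For $r\in\R^m$, let $\delta_rx:=\sum_ir_ix_i$. A set $\cR\subset(0,\infty)^m$ is a \emph{chain} if it is totally ordered by the coordinatewise order. For example, if $A$ is diagonalizable with eigenvalues in $(1,\infty)$ and eigenspaces $V_i$, then the group $\{A^s:s\in\R\}$ corresponds to a chain.

The main result is as follows.

\begin{theorem}\label{thm:main}
Let $K\subset\R^d$ be a convex body with $\delta_\eps K=K$ for all $\eps\in\{-1,1\}^m$. Let $\cR$ be a chain and $\cK=\{\delta_rK:r\in\cR\}$.
\begin{enumerate}[(i)]
\item For $p\in[2,\infty]$, we have $\|\cM_\cK f\|_{p}\le C\|f\|_{p}$ with an absolute constant $C$.
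\item If all $V_i$ are one-dimensional, that is, if $K$ is unconditional, then $\|\cM_\cK f\|_{p}\le C_p\|f\|_{p}$ for all $p\in(1,\infty]$, where $C_p$ depends only on $p$.
\end{enumerate}
\end{theorem}

The case $m=1$ of (i) is the theorem of \cite{B1}, and the chain $\{(t,\dots,t):t>0\}$ in (ii) gives the theorem of \cite{MNSW}. Neither result is used in the proof. Part (ii) covers all mixed homogeneities $\diag(t^{a_1},\dots,t^{a_d})$, uniformly in $a\in(0,\infty)^d$. We do not treat $p<2$ for general bodies as in (i).

The isotropic proofs use that a frequency $\xi$ satisfies $|t\xi|\asymp1$ for boundedly many dyadic $t$, so that different scales can be summed in a square function. Along a chain, $|\delta_r\xi|$ may stay nearly constant while the volume of $\delta_rK$ doubles arbitrarily often, and the times at which it moves depend on $\xi$. The main new tool is an $L^2$ maximal multiplier theorem for this situation (Proposition~\ref{prop:L2}), proved by Kolmogorov chaining for Walsh series. To reach $p<2$, we first bound a smoothed operator (Proposition~\ref{prop:Lp}). Here we use the forward-backward martingale decomposition of Lyons and Zheng \cite{LZ} and a variant of Stein's argument for square functions below $L^2$ \cite{St70}. The smoothing is then removed by a finite difference of high order. This last device and a stronger form of the Fourier estimate \eqref{eq:W} appear in \cite{MNSW}, which builds on \cite{B3}.

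The reflection invariance in Theorem~\ref{thm:main} cannot be weakened to $K=-K$.

\begin{theorem}\label{thm:counter}
For every $p\in(1,\infty)$ and $C>0$, there exist $d\in\N$, a diagonal matrix $A$ with diagonal entries in $(1,\infty)$, and a symmetric convex body $K\subset\R^d$ such that $A^sK$ increases with $s\in\R$, and the maximal operator of $\{A^jK:j\in\Z\}$ has norm larger than $C$ on $L^p(\R^d)$.
\end{theorem}

\subsection{Ellipsoids and Triebel-Lizorkin spaces}

Every expansive matrix $A$, diagonalizable or not, admits a centered ellipsoid $\Omega$ with $\Omega\subset A\Omega$; see \cite[Lemma~2.2]{Bow}. We treat arbitrary \emph{nested} families of centered ellipsoids, meaning families totally ordered by inclusion. Their axes need not agree. If $E$ is the image of the unit ball under a positive definite matrix $\Sigma^{1/2}$, put
\[
 S_Ef(x):=\int_{S^{d-1}}f(x+\Sigma^{1/2}y)\,d\sigma(y),
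\]
where $\sigma$ is the normalized surface measure.

\begin{theorem}\label{thm:ell}
Let $\cE$ be a nested family of centered ellipsoids in $\R^d$. The following estimates hold with constants independent of $d$ and $\cE$.
\begin{enumerate}[(i)]
\item For $p\in(1,\infty)$ and $q\in(1,\infty]$,
\[
 \big\|(\cM_\cE f_k)_k\big\|_{L^p(\ell^q)}\le C_{p,q}\big\|(f_k)_k\big\|_{L^p(\ell^q)} .
\]
\item If $d\ge3$ and $p>d/(d-1)$, then $\|\sup_{E\in\cE}|S_Ef|\|_p\le C_p\|f\|_p$ for all $f\in\mathcal S(\R^d)$.
\end{enumerate}
\end{theorem}

For concentric balls, (i) is due to Deleaval and Kriegler \cite{DK}, and (ii) is Stein's theorem \cite{St76,SS}, whose range of $p$ is sharp. Surface averages over a fixed one-parameter dilation group go back to Greenleaf \cite{Gre}. Nestedness matters in (ii) even for fixed $d$: the supremum over all axis-parallel ellipsoids is unbounded for $p<(d+1)/(d-1)$; see \cite{HZ}.

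Let $\varphi\in\mathcal S(\R^d)$ be an analyzing vector for $A$ as in \cite{BH,KVV}, and put $\varphi_j=|\det A|^j\varphi(A^j\cdot)$. The Triebel-Lizorkin quasi-norm is $\|f\|_{\TL}=\|(|\det A|^{\alpha j}f*\varphi_j)_{j\in\Z}\|_{L^p(\ell^q)}$. With $\cE=\{A^k\Omega:k\in\Z\}$, define
\[
 \varphi^\sharp_{j,\beta}f:=\big(\cM_\cE|f*\varphi_j|^{1/\beta}\big)^\beta .
\]

\begin{corollary}\label{cor:TL}
Let $p\in(0,\infty)$, $q\in(0,\infty]$, $\alpha\in\R$ and $\beta>\max\{1/p,1/q\}$. Then
\[
 \|f\|_{\TL}\le\big\|\big(|\det A|^{\alpha j}\varphi^\sharp_{j,\beta}f\big)_{j\in\Z}\big\|_{L^p(\ell^q)}\le C_{p,q,\beta}\|f\|_{\TL},
\]
where the constant is independent of $d$, $A$, $\Omega$, $\varphi$ and $\alpha$.
\end{corollary}

The Peetre maximal function of \cite{KVV} is bounded pointwise by a multiple of $\varphi^\sharp_{j,\beta}f$; see \cite[Lemma~3.4]{KVV}. Thus the dependence on $A$ and $d$ in the discrete characterization of \cite[Theorem~3.5]{KVV} is confined to this pointwise comparison.

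\subsection{General notation}

Constants in $\lesssim$ and $\asymp$ are absolute unless a dependence is indicated. The Fourier transform of functions is unitary, with phase $e^{-ix\cdot\xi}$. For a probability measure $\mu$, we write $\widehat\mu$ for its characteristic function. The Fourier multiplier with symbol $M$ is $M(D)$. For a bounded continuous $M$, let $\|M\|_{*,p}$ be the least constant such that
\[
 \Big\|\max_{r\in\cR}|(M\circ\delta_r)(D)f|\Big\|_p\le\|M\|_{*,p}\|f\|_p
\]
for all finite chains $\cR$ and all $f\in L^2\cap L^p$. By continuity of the averages and monotone convergence, it suffices to prove Theorems~\ref{thm:main} and \ref{thm:ell} for finite families.

\section{Fourier decay and extrapolation}

This section contains two preparatory lemmas.

\subsection{Fourier decay}

Let $K$ be as in Theorem~\ref{thm:main}, let $\mu$ be the uniform distribution on $K$, and let $X$ have law $\mu$. After a linear change of variables, $X$ has identity covariance. The reflection invariance then makes the spaces $V_i$ mutually orthogonal. We assume this normalization throughout.

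For $\eta\in\R^d$ and $s\in\R^m$, put
\[
 b(\eta):=\sum_i\log(1+|\eta_i|^2),\qquad b(s):=\sum_i\log(1+s_i^2).
\]
Given a function $M$ on $\R^d$ and a tuple $\theta$ of unit vectors $\theta_i\in V_i$, write $M_\theta(s):=M(\sum_is_i\theta_i)$.

We use the following standard facts; see \cite{BGVV}. Marginals of $\mu$ are log-concave. A centered log-concave density on $\R^j$ with identity covariance is bounded by a constant depending only on $j$, and its moments are bounded in terms of $j$ and their order.

\begin{lemma}\label{lem:fourier}
For all $L\in\N$, all $\theta$ and all multi-indices $|\gamma|\le3$,
\[
 |\partial^\gamma\widehat\mu_\theta(s)|\lesssim_L(1+|s|)^{-3/4}(1+b(s))^{-L},\qquad s\in\R^m.
\]
\end{lemma}

\begin{proof}
The function $\phi=\widehat\mu_\theta$ is the characteristic function of $\Xi=(X\cdot\theta_i)_i$. This vector is log-concave, has identity covariance, and its law is invariant under sign changes. Its one-dimensional marginals have bounded unimodal densities, so $|\phi(s)|\lesssim(1+|s|)^{-1}$.

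Put $w_i=\min\{1,s_i^2\}$ and $W=\sum_iw_i$. We claim that
\begin{equation}\label{eq:W}
 |\phi(s)|\lesssim_k(1+W)^{-k/8},\qquad k\in\N.
\end{equation}
Assume $W\ge1$. By sign invariance,
\[
 |\phi(s)|=\Big|\E\prod_i\cos(s_i\Xi_i)\Big|\le\E\exp\Big(-\frac12\sum_i\sin^2(s_i\Xi_i)\Big).
\]
Let $\tau=W^{-1/4}$ and $B_i=\{\sin^2(s_i\Xi_i)<\tau^2w_i\}$. The set $\{x:\sin^2(s_ix)<\tau^2w_i\}$ meets every unit interval in measure $\lesssim\tau$. For distinct $i_1,\dots,i_j$, we distinguish whether all of the corresponding $|\Xi_i|$ are at most $\tau^{-1/2}$, and obtain $\PP(B_{i_1}\cap\dots\cap B_{i_j})\lesssim_j\tau^{j/2}$. Since $w_i\le1$, expanding the power gives
\[
 \E\Big(\sum_iw_i\one_{B_i}\Big)^k\lesssim_k\sum_{j\le k}(\tau^{1/2}W)^j\lesssim_kW^{7k/8}.
\]
Hence $\sum_iw_i\one_{B_i}\le W/2$ outside an event of probability $\lesssim_kW^{-k/8}$. In that case $\sum_i\sin^2(s_i\Xi_i)\ge\sqrt W/2$, and \eqref{eq:W} follows.

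Since $b(s)\lesssim W\log(2+|s|)$, a geometric mean of the two estimates gives
\[
 |\phi(s)|\lesssim_L(1+|s|)^{-4/5}(1+b(s))^{-L}\quad\text{for every }L.
\]
The right side changes by a bounded factor on a unit cube through $s$ in the at most three variables that occur in $\gamma$. On this cube, $\|\phi\|_{C^{48}}\lesssim1$ by the moment bounds. The interpolation inequality $\|\phi\|_{C^3}\lesssim\|\phi\|_\infty^{15/16}\|\phi\|_{C^{48}}^{1/16}$ on the cube completes the proof.
\end{proof}

\subsection{Extrapolation}

In the next lemma, the operators map scalar functions linearly to functions with values in some $\mathbb C^n$, equipped with the maximum norm. They act componentwise on sequences of functions.

\begin{lemma}\label{lem:extra}
Let $p,q\in(1,\infty)$. There are $L\in\N$ and $p_0,q_0\in(1,\infty)$, with $p_0=q_0$ if $p=q$ and $p_0<2$ if $p<2$, such that the bounds
\[
 \|U-U_j\|_{L^2}\le C2^{-jL},\qquad\|U_j\|_{L^{p_0}(\ell^{q_0})}\le C4^j\quad(j\ge0),\qquad\|U_0\|_{L^p(\ell^q)}\le C
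\]
on the operator norms imply $\|U\|_{L^p(\ell^q)}\lesssim C$.
\end{lemma}

\begin{proof}
Choose $t\in(0,1)$ so small that the equations $1/p=(1-t)/p_0+t/2$ and $1/q=(1-t)/q_0+t/2$ define $p_0,q_0\in(1,\infty)$, and take $L\ge3/t$. Complex interpolation gives $\|U_{j+1}-U_j\|_{L^p(\ell^q)}\lesssim C2^{-j}$. Summing over $j$ proves the claim.
\end{proof}

\section{Maximal multiplier estimates along chains}

This section proves the $L^2$ estimates. They are obtained for Walsh series and then transferred to $\R^d$.

\subsection{A maximal inequality for Walsh series}

Let $\eps_1,\dots,\eps_N$ be independent uniform signs. For $0\le n\le N$, let $\E_n$ be the conditional expectation given $\cG_n=\sigma(\eps_j:j>n)$. Write $\eps_T=\prod_{j\in T}\eps_j$.

Let $k\in\{0,1,2\}$. An \emph{interval system of order $k$} assigns to each $T\subset\{1,\dots,N\}$ with $\#T=k$ a possibly empty family $\cI_T$ of pairwise disjoint integer intervals contained in $[\max T,N]$. Here $\max\emptyset=0$. Sums over $T,I$ run over all such $T$ and all $I\in\cI_T$.

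\begin{lemma}\label{lem:walsh}
For every interval system and all functions $F_{T,I}$ of the signs,
\[
 \E\max_{0\le n\le N}\Big|\sum_{T,I}\one_I(n)\,\eps_T\,\E_nF_{T,I}\Big|^2\lesssim\sum_{T,I}\E|F_{T,I}|^2 .
\]
\end{lemma}

\begin{proof}
For $k\ge1$ we may assume that $\min I>\max T$ for all $I\in\cI_T$. To arrange this, move $\eps_j$ to position $2j-1$, put new signs at the even positions, and replace each interval $[a,a']$ by $[2a,2a']$.

\step1 Put $v_n(T)=\sum_{I\in\cI_T}\one_I(n)\E_nF_{T,I}$. Regard $v_n=(v_n(T))_T$ as a vector in $\ell^2$, and set $v_{N+1}=0$. Define
\[
 \omega_n:=\sup\Big\{\sum_a|v_{n_a}-v_{n_{a+1}}|^3:n\le n_0<n_1<\dots\le N+1\Big\}.
\]
Then $\omega_n$ is $\cG_n$-measurable, $\omega_{N+1}=0$, and $|v_n-v_{n'}|^3\le\omega_n-\omega_{n'}$ for $n<n'$.

Let $F^*_{T,I}$ be the sum of the maximal function and the $3$-variation of the reverse martingale $(\E_nF_{T,I})_n$. The inequalities of Doob and L\'epingle \cite{Le} give $\|F^*_{T,I}\|_2\lesssim\|F_{T,I}\|_2$. Since the intervals in $\cI_T$ are disjoint, the $3$-variation of $(v_n(T))_n$ is $\lesssim(\sum_I(F^*_{T,I})^3)^{1/3}$. The triangle inequality in $\ell^{3/2}$ therefore yields
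\begin{equation}\label{eq:omega}
 \E\,\omega_0^{2/3}\lesssim\sum_{T,I}\E(F^*_{T,I})^2\lesssim\sum_{T,I}\E|F_{T,I}|^2 .
\end{equation}

\step2 Define a continuous path $c(u)$, $u\ge0$, by setting $c(\omega_n)=v_n$, interpolating linearly, and keeping $c$ constant after $\omega_0$. Then
\[
 |c(u')-c(u)|\le3(u'-u)^{1/3}\one_{\{\omega_0>u\}},\qquad u<u'.
\]
If $k\ge1$ and $t=\max T$, then the coordinate $c_T(u)$ is $\cG_t$-measurable. Indeed, it vanishes on $\{u\ge\omega_t\}$, and on $\{u<\omega_t\}$ it is determined by $(v_n,\omega_n)_{n\ge t}$.

For any $\cG_{\max T}$-measurable coefficients $c_T$, we have
\[
 \Big\|\sum_T\eps_Tc_T\Big\|_4\lesssim\Big\|\Big(\sum_T|c_T|^2\Big)^{1/2}\Big\|_4 .
\]
This is trivial for $k=0$ and is Burkholder's inequality for $k=1$. For $k=2$, apply Burkholder's inequality to the outer sum in $\sum_i\eps_i\sum_{j>i}\eps_jc_{\{i,j\}}$, and then its $\ell^2$-valued version to the sum over $j$. Consequently, $Y(u)=\sum_T\eps_Tc_T(u)$ satisfies
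\begin{equation}\label{eq:incr}
 \|Y(u')-Y(u)\|_4\lesssim(u'-u)^{1/3}\,\PP(\omega_0>u)^{1/4},\qquad u<u'.
\end{equation}

\step3 For $l\in\Z$, let $\pi_l=\PP(\omega_0>2^l)$ and $Z_l=\sup_{2^l\le u\le2^{l+1}}|Y(u)-Y(2^l)|$. Dyadic subdivision of $[2^l,2^{l+1}]$ and \eqref{eq:incr} give
\[
 \|Z_l\|_4\lesssim\sum_{a\ge0}2^{a/4}2^{(l-a)/3}\pi_l^{1/4}\lesssim2^{l/3}\pi_l^{1/4}.
\]
Moreover, $Z_l$ vanishes outside $\{\omega_0>2^l\}$. With $q_l=2^{2l/3}\pi_l$, H\"older's inequality shows for $l\le l'$ that
\[
 \E Z_lZ_{l'}\lesssim2^{(l+l')/3}\pi_l^{1/4}\pi_{l'}^{3/4}=2^{(l-l')/6}q_l^{1/4}q_{l'}^{3/4}.
\]
Thus $\E(\sum_lZ_l)^2\lesssim\sum_lq_l\lesssim\E\,\omega_0^{2/3}$. The maximum in the lemma is at most $\sup_u|Y(u)|\le\sum_lZ_l$, so \eqref{eq:omega} finishes the proof.
\end{proof}

\subsection{Transference}

Let $z_1,\dots,z_N$ be independent random vectors in $\R^d$, and put
\[
 p_j(\xi)=\E\sin^2(z_j\cdot\xi),\qquad p_T=\prod_{j\in T}p_j,\qquad P_n=\prod_{j\le n}(1-p_j),\qquad\rho_n=\sum_{j\le n}p_j .
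\]

\begin{lemma}\label{lem:transfer}
Given an interval system and bounded measurable functions $c_{T,I}$ on $\R^d$, let $m_n=P_n\sum_{T,I}\one_I(n)c_{T,I}\,p_T$. Then
\[
 \Big\|\max_n|m_n(D)f|\Big\|_2^2\lesssim\int_{\R^d}\sum_{T,I}|c_{T,I}|^2p_T\,|\widehat f|^2\,d\xi .
\]
\end{lemma}

We call $\sum_{T,I}|c_{T,I}|^2p_T$ the \emph{cost} of the representation. The coefficients may depend on $\xi$ in any way, but the interval system may not.

\begin{proof}
With $\widetilde c_{T,I}=c_{T,I}\prod_{j\in T}(1-p_j)$, independence shows that $m_n$ is the expectation of
\[
 m_n^z(\xi)=\sum_{T,I}\one_I(n)\,\widetilde c_{T,I}(\xi)\prod_{j\in T}\sin^2(z_j\cdot\xi)\prod_{j\le n,\,j\notin T}\cos^2(z_j\cdot\xi).
\]
Fix the vectors $z_j$. Let $f_{T,I}$ have Fourier transform $\widetilde c_{T,I}\prod_{j\in T}(i\sin(z_j\cdot\xi))\widehat f$, and put
\[
 U_n(x,\eps)=\sum_{T,I}\one_I(n)\,\eps_T\,\E_n\Big[f_{T,I}\Big(x+\sum_{j\notin T}\eps_jz_j\Big)\Big].
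\]
Then $m_n^z(D)f(y)=\E_\eps U_n(y-\sum_j\eps_jz_j,\eps)$. Indeed, on the Fourier side an index $j>n$ contributes the factor $1$, an index $j\le n$ outside $T$ contributes $\cos^2(z_j\cdot\xi)$, and an index $j\in T$ contributes $\sin^2(z_j\cdot\xi)$. By Jensen's inequality, translation invariance and Lemma~\ref{lem:walsh},
\[
 \Big\|\max_n|m_n^z(D)f|\Big\|_2^2\le\int\E_\eps\max_n|U_n(x,\eps)|^2\,dx\lesssim\sum_{T,I}\|f_{T,I}\|_2^2 .
\]
Taking the expectation in the $z_j$ proves the claim.
\end{proof}

\begin{corollary}\label{cor:slow}
Suppose that, on $\supp\widehat f$, we have $p_j\le1/2$ for all $j$ and one of the following holds.
\begin{enumerate}[(i)]
\item $m_n=P_n\sum_{j=0}^na_j$, where $|a_0|\le\alpha$ and $|a_j|\le\alpha p_j\one_{\{\rho_{j-1}\le C\}}$ for $j\ge1$.
\item $|m_0|\le\alpha$, $|m_n-m_{n-1}|\le\alpha p_n$, and $m_n=0$ wherever $\rho_n>C$.
\end{enumerate}
Then $\|\max_n|m_n(D)f|\|_2\lesssim_C\alpha\|f\|_2$.
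\end{corollary}

\begin{proof}
For (i), use order $0$ for $a_0$. For the other terms use order $1$, with $\cI_{\{j\}}=\{[j,N]\}$ and coefficients $a_j/p_j$, where $0/0=0$. The cost is $\lesssim_C\alpha^2$. Case (ii) reduces to (i), because $P_n\ge e^{-2\rho_n}$, $|m_n|\le(1+C)\alpha$ and
\begin{equation}\label{eq:quot}
 \frac{m_n}{P_n}-\frac{m_{n-1}}{P_{n-1}}=\frac{m_n-m_{n-1}+p_nm_{n-1}}{P_n}.\qedhere
\end{equation}
\end{proof}

\subsection{Oscillating symbols}

Corollary~\ref{cor:slow} does not suffice for convex bodies, since $\widehat\mu(\delta_r\xi)$ may have unbounded variation along a chain. Interval systems of order two remove this difficulty. We call a continuous function $M$ on $\R^d$ a \emph{symbol} if every $M_\theta$ is $C^3$ and even in each variable.

\begin{proposition}\label{prop:L2}
Let $R,\beta\ge1$. Let $M$ be a symbol such that every $M_\theta$ is supported in $\{s:|s|\le R,\ b(s)\le\beta\}$ and satisfies $|\partial^\gamma M_\theta|\le1$ for $|\gamma|\le3$. Then
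\[
 \|M\|_{*,2}\lesssim R^{1/2}\beta^3 .
\]
\end{proposition}

\begin{proof}
We may assume that $\widehat f$ has compact support. The argument has four steps.

\step1 We first discretize. By rounding down and passing to the limit, we may assume that all $\log r_i$, $r\in\cR$, lie in $h\Z$, where $h=2^{-l_*}$ and $l_*\in\N$. After inserting further points, the chain is $r(0)\le\dots\le r(N)$, where $\lambda(n)=(\log r_i(n))_i$ arises from $\lambda(n-1)$ by adding $h$ to a single coordinate $i(n)$. We also arrange that $\lambda(0)\in\Z^m$ and $r_i(0)|\xi_i|\le e^{-2}$ on $\supp\widehat f$.

With probability $h/\beta$, let $z_n$ be $r_{i(n)}(n)$ times a standard Gaussian vector in $V_{i(n)}$. Otherwise let $z_n=0$. Writing $s_i(n)=r_i(n)|\xi_i|$, we get
\begin{equation}\label{eq:pn}
 p_n=\frac h{2\beta}\big(1-e^{-2s_{i(n)}(n)^2}\big)\asymp\frac h\beta\min\{1,s_{i(n)}(n)^2\}.
\end{equation}

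Fix $\xi\in\supp\widehat f$ with all $\xi_i\ne0$, and put $\theta_i=\xi_i/|\xi_i|$. Let $t_i$ be the least integer with $e^{t_i}|\xi_i|\ge1$. Then $t_i\ge\lambda_i(0)+2$. For $0\le l\le l_*$, define
\[
 s_i^l(n)=\begin{cases}s_i(n),&\lambda_i(n)\le t_i,\\ \exp\big(2^{-l}\lfloor2^l\lambda_i(n)\rfloor\big)|\xi_i|,&\lambda_i(n)>t_i.\end{cases}
\]
Then $M(\delta_{r(n)}\xi)=\sum_{l=0}^{l_*}W_n^l$, where
\[
 W^0_n=M_\theta(s^0(n)),\qquad W^l_n=M_\theta(s^l(n))-M_\theta(s^{l-1}(n))\quad(l\ge1).
\]
Put $\alpha_l=\min\{1,2^{-l}\beta R\}$. Since $\sum_l2^{l/2}\alpha_l\lesssim(\beta R)^{1/2}$, it suffices to prove
\begin{equation}\label{eq:goal}
 \Big\|\max_n|W_n^l(D)f|\Big\|_2\lesssim2^{l/2}\beta^{5/2}\alpha_l\|f\|_2 .
\end{equation}
From now on $l$ is fixed and $W_n=W_n^l$.

\step2 We next estimate $W_n$ and its increments. Let $n_*$ be the first $n$ with $|s^0(n)|>R$ or $b(s^0(n))>\beta$. Then $W_n=0$ for $n\ge n_*$, and we may assume $n_*\ge1$. If there is no such $n$, put $n_*=N$. In both cases $s(n_*)\le e^2s^0(n_*-1)$ coordinatewise, so $|s(n_*)|\lesssim R$ and $b(s(n_*))\lesssim\beta$. Together with \eqref{eq:pn}, this gives
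\begin{equation}\label{eq:count}
 \rho_{n_*}\lesssim1,\qquad\sum_{i:\,\lambda_i(n_*)\ge t_i}\big(1+\lambda_i(n_*)-t_i\big)\lesssim\beta .
\end{equation}
For $n\le n_*$ and $l\ge1$, the vector $s^l(n)-s^{l-1}(n)$ thus has $\lesssim\beta$ nonzero entries, each of size $\lesssim2^{-l}R$. Hence $|W_n|\lesssim\alpha_l$.

The sets $\Gamma_i=\{n\ge1:i(n)=i,\ \lambda_i(n)\in2^{-l}\Z\}$ do not depend on $\xi$. Call $n\le n_*$ a \emph{node} if $n\in\Gamma_i$ and $\lambda_i(n)\ge t_i$, where $i=i(n)$. A node is \emph{initial} if $\lambda_i(n)=t_i$. By \eqref{eq:count}, there are $\lesssim2^l\beta$ nodes, of which $\lesssim\beta$ are initial.

Let $1\le n\le n_*$ not be a node, and let $i=i(n)$. If $\lambda_i(n)>t_i$, then $W_n=W_{n-1}$. Otherwise $s_i(n)<e$, and the only change in the arguments of $M_\theta$ is that their $i$-th entry moves from $e^{-h}s_i(n)$ to $s_i(n)$. Evenness gives $|\partial_iM_\theta(s)|\le|s_i|$ and $|\partial_i\partial_jM_\theta(s)|\le|s_i|$ for $j\ne i$, so $|W_n-W_{n-1}|\lesssim\alpha_lh\,s_i(n)^2$. In either case,
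\begin{equation}\label{eq:nonnode}
 |W_n-W_{n-1}|\lesssim\alpha_l\beta p_n .
\end{equation}

\step3 We now split off the slowly varying part. Write $W_n/P_n=A_n+B_n$, where $B_n$ is the sum of the increments $W_j/P_j-W_{j-1}/P_{j-1}$ over the nodes $j\le n$. By \eqref{eq:quot}, \eqref{eq:count} and \eqref{eq:nonnode}, the increments of $A_n$ are $\lesssim\alpha_l\beta p_n$, and they vanish for $n>n_*$. Corollary~\ref{cor:slow}(i) therefore gives the bound $\alpha_l\beta$ for the maximal operator of $(P_nA_n)_n$. It also follows that $|A_n|\lesssim\alpha_l\beta$, and hence $|B_n|\lesssim\alpha_l\beta$.

If $n_1<\dots<n_J$ are the nodes and $n_{J+1}=N+1$, then
\begin{equation}\label{eq:B}
 B_n=\sum_{a=1}^JB_{n_a}\one_{[n_a,n_{a+1})}(n).
\end{equation}

\step4 It remains to represent \eqref{eq:B} by interval systems. Write $p(S)=\sum_{n\in S}p_n$.

Consider first those $a<J$ for which $n_{a+1}$ is not initial. For $T=\{n,n'\}$, let $\cI_T$ consist of all intervals $[u,u')$ with $u\ge\max T$ such that $u<u'$ are consecutive elements of $\Gamma_{i(n)}\cup\Gamma_{i(n')}$. This is an interval system of order two, independent of $\xi$.

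Given such an $a$, put $i=i(n_a)$ and $j=i(n_{a+1})$. The element of $\Gamma_j$ preceding $n_{a+1}$ is a node, so it is at most $n_a$. Thus $\lambda_i(n_a)\ge t_i$ and $\lambda_j(n_a)\ge t_j$. Any element of $\Gamma_i\cup\Gamma_j$ between $n_a$ and $n_{a+1}$ would therefore be a node, so these two are consecutive in $\Gamma_i\cup\Gamma_j$. The sets
\begin{align*}
 S&=\{n:i(n)=i,\ t_i-1<\lambda_i(n)\le t_i\},\\
 S'&=\{n:i(n)=j,\ t_j-2<\lambda_j(n)\le t_j-1\}
\end{align*}
are disjoint and contained in $[1,n_a]$, and $p(S)\asymp p(S')\asymp1/\beta$ by \eqref{eq:pn}. For $I=[n_a,n_{a+1})$ and $T=\{n,n'\}$ with $n\in S$, $n'\in S'$, set
\[
 c_{T,I}=\frac{B_{n_a}}{p(S)p(S')}.
\]
All other coefficients are zero. Then $\sum_Tc_{T,I}p_T=B_{n_a}$, so these coefficients represent the terms under consideration. Their total cost is $\lesssim2^l\beta\cdot(\alpha_l\beta)^2\cdot\beta^2$.

There are $\lesssim\beta$ remaining terms in \eqref{eq:B}. Writing $\one_{[u,u')}=\one_{[u,N]}-\one_{[u',N]}$, we express their sum as $\sum_ue_u\one_{[u,N]}$, where $u$ runs over $\lesssim\beta$ nodes and $|e_u|\lesssim\alpha_l\beta$. Let $n^+$ be the least element of $\Gamma_{i(n)}$ with $n^+\ge n$. Put $\cI_{\{n\}}=\{[n^+,N]\}$, or $\cI_{\{n\}}=\emptyset$ if $n^+$ does not exist. For a node $u$, the set $S_u=\{n:n^+=u\}$ has $p(S_u)\asymp2^{-l}/\beta$. The coefficients $e_u/p(S_u)$ for $n\in S_u$ represent the remaining terms, at cost $\lesssim\beta\cdot(\alpha_l\beta)^2\cdot2^l\beta$.

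Two applications of Lemma~\ref{lem:transfer} now give \eqref{eq:goal}.
\end{proof}

\begin{corollary}\label{cor:L2}
If a symbol $M$ satisfies $|\partial^\gamma M_\theta(s)|\le(1+|s|)^{-3/4}(1+b(s))^{-4}$ for all $\theta$, $s$ and $|\gamma|\le3$, then $\|M\|_{*,2}\lesssim1$.
\end{corollary}

\begin{proof}
Decompose $M$ by smooth dyadic partitions of unity in the quantities $1+|\eta|^2\asymp R^2$ and $1+b(\eta)\asymp\beta$. The partial derivatives in $s$ of the cutoffs, up to order three, are uniformly bounded. By Proposition~\ref{prop:L2}, each piece has norm $\lesssim R^{-1/4}\beta^{-1}$, and this is summable over dyadic $R,\beta\ge1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:main}(i)]
Lemma~\ref{lem:fourier} and Corollary~\ref{cor:L2} give $\|\widehat\mu\|_{*,2}\lesssim1$. Interpolation with the trivial bound for $p=\infty$ completes the proof.
\end{proof}

\section{Unconditional convex bodies}

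In this section $m=d$ and the $V_i$ are the coordinate axes.

\subsection{The smoothed operator}

The following estimate holds for all $p\in(1,2]$, with a loss that is polynomial in the smoothing parameter.

\begin{proposition}\label{prop:Lp}
For $p\in(1,2]$ and $\kappa\in(0,1]$, we have $\|\widehat\mu\,e^{-\kappa b}\|_{*,p}\lesssim_p\kappa^{-2}$.
\end{proposition}

\begin{proof}
Constants in this proof may depend on $p$. Place the given finite chain on a continuous path $r(t)$, $0\le t\le t_1$, made of finitely many pieces. On each piece, one coordinate $\log r_i$, $i=i(t)$, grows at unit speed and the others are constant. Write $\delta_t=\delta_{r(t)}$, and let $e_t$ be $r_i(t)$ times the $i$-th unit vector. With $\vartheta(z)=e^{-|z|}/2$, put
\[
 \mu_tg(y)=\E g(y+\delta_tX),\qquad\cL_tg(y)=\int_\R\big(g(y+ze_t)-g(y)\big)\vartheta(z)\,dz .
\]
The multiplier of $\cL_t$ is $-(e_t\cdot\xi)^2/(1+(e_t\cdot\xi)^2)$.

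\step1 We compute $\partial_t\mu_t$. Given the other coordinates, $X_i$ is uniform on an interval $[-H,H]$, and $\E H^6=7\E X_i^6\lesssim1$. Let $\tau=(H^2-X_i^2)/2$, and let $X^*$ arise from $X$ by replacing $X_i$ with $H\operatorname{sgn}X_i$. For a smooth function $\phi$ on $\R$, integration by parts gives, conditionally on the other coordinates,
\begin{equation}\label{eq:ibp}
 \E[X_i\phi'(X_i)]=\E[\tau\phi''(X_i)]=\E[\phi(X_i^*)-\phi(X_i)].
\end{equation}
The function $\psi=\vartheta*\phi-\phi$ satisfies $\phi''=\psi-\psi''$. Applying \eqref{eq:ibp} to both $\phi$ and $\psi$ yields $\E[X_i\phi'(X_i)]=\E[(1+\tau)\psi(X_i)-\psi(X_i^*)]$. Therefore
\begin{equation}\label{eq:mudot}
 \partial_t\mu_t=\cL_tQ_t,\qquad Q_tg(y):=\E\big[(1+\tau)g(y+\delta_tX)-g(y+\delta_tX^*)\big].
\end{equation}

\step2 Let $\Pi$ be a Poisson point process on $[0,t_1]\times\R$ with intensity $\kappa\,ds\,\vartheta(z)\,dz$. Under the measure $dx\otimes\PP$, consider
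\[
 Y_t=x+\sum_{(s,z)\in\Pi,\ s\le t}ze_s .
\]
Norms of random quantities refer to this measure. Each $Y_t$ has Lebesgue distribution. The operator $P_t$ of convolution with the law of $Y_t-Y_0$ satisfies $\partial_tP_t=\kappa\cL_tP_t$, and its multiplier is $\exp(-\frac\kappa2(b(\delta_t\xi)-b(\delta_0\xi)))$.

For a bounded measurable function $w_s(y)$ and a jump time $s$, put $\Delta_sw=w_s(Y_s)-w_s(Y_{s-})$, and let $S(w)=(\sum_s|\Delta_sw|^2)^{1/2}$. Define
\[
 N_t^+=\sum_{s\le t}\Delta_sw-\kappa\int_0^t\cL_sw_s(Y_s)\,ds,\qquad
 N_t^-=-\sum_{s>t}\Delta_sw-\kappa\int_t^{t_1}\cL_sw_s(Y_s)\,ds .
\]
For fixed $Y_0$, the process $N^+$ is a martingale. The pair $(Y_{t_1},\Pi)$ also has law $dx\otimes\PP$, and $\vartheta$ is even. Hence, for fixed $Y_{t_1}$, the process $N^-$ is a martingale in reversed time. Both have quadratic variation $S(w)^2$, and
\[
 N_t^++N_0^--N_t^-=-2\kappa\int_0^t\cL_sw_s(Y_s)\,ds .
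\]
The Burkholder-Davis-Gundy inequality thus gives
\begin{equation}\label{eq:LZ}
 \Big\|\sup_t\Big|\kappa\int_0^t\cL_sw_s(Y_s)\,ds\Big|\Big\|_p+\Big\|\sup_t\Big|\sum_{s\le t}\Delta_sw\Big|\Big\|_p\lesssim\|S(w)\|_p .
\end{equation}

Let $0\le f\in C_c^\infty(\R^d)$. Put $g_t=P_tf$, $u_t=\mu_tg_t$, $v_t=Q_tg_t$ and $u^*=\sup_tu_t(Y_t)$. By \eqref{eq:mudot},
\[
 u_t(Y_t)=u_0(Y_0)+\sum_{s\le t}\Delta_su+\int_0^t\cL_s(\kappa u_s+v_s)(Y_s)\,ds .
\]
Since $\#\Pi$ has finite moments, this identity shows that $\|u^*\|_p<\infty$. Together with \eqref{eq:LZ}, it gives
\begin{equation}\label{eq:ustar}
 \|u^*\|_p\lesssim\|f\|_p+\|S(u)\|_p+\kappa^{-1}\|S(v)\|_p .
\end{equation}

\step3 We bound the square functions pointwise. Let $G_s=g_s^{p/2}$. For given $s,y,z$, put $y_0=y+\delta_sX$, $y_1=y+\delta_sX^*$ and
\[
 J=|G_s(y_0+ze_s)-G_s(y_0)|+|G_s(y_1+ze_s)-G_s(y_1)|+|G_s(y_1)-G_s(y_0)|.
\]
All four values of $G_s$ here are at most $G_s(y_0)+J$. Since $1\le2/p<2$, the mean value theorem gives, for $j\in\{0,1\}$,
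\[
 |g_s(y_j+ze_s)-g_s(y_j)|\lesssim g_s(y_0)^{1-p/2}J+J^{2/p}.
\]
Define $\Phi(s,y,z)=\E_X[(1+H^2)^2J^2]$. Multiply the last inequality by $1+H^2$ and take the expectation in $X$. By the inequalities of Cauchy-Schwarz and Jensen, every $(s,z)\in\Pi$ satisfies
\[
 |\Delta_su|+|\Delta_sv|\lesssim u_s(Y_{s-})^{1-p/2}\,\Phi(s,Y_{s-},z)^{1/2}+\Phi(s,Y_{s-},z)^{1/p}.
\]
With $\Theta=\sum_{(s,z)\in\Pi}\Phi(s,Y_{s-},z)$, we obtain $S(u)+S(v)\lesssim(u^*)^{1-p/2}\Theta^{1/2}+\Theta^{1/p}$. By H\"older's inequality,
\begin{equation}\label{eq:S}
 \|S(u)\|_p+\|S(v)\|_p\lesssim\|u^*\|_p^{1-p/2}\|\Theta\|_1^{1/2}+\|\Theta\|_1^{1/p}.
\end{equation}

\step4 We show that $\|\Theta\|_1\lesssim\|f\|_p^p$. Plancherel's theorem and the inequality $\min\{4,a^2\eta^2\}\le(4+a^2)\eta^2/(1+\eta^2)$ give
\[
 \|G_s(\cdot+ae_s)-G_s\|_2^2\le(4+a^2)\langle-\cL_sG_s,G_s\rangle,\qquad a\in\R.
\]
Since $|X_i^*-X_i|\le H$ and $\E H^6\lesssim1$, it follows that
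\[
 \|\Theta\|_1=\kappa\int_0^{t_1}\!\!\int_\R\int_{\R^d}\Phi(s,y,z)\,dy\,\vartheta(z)\,dz\,ds\lesssim\kappa\int_0^{t_1}\langle-\cL_sG_s,G_s\rangle\,ds .
\]
For $a,c\ge0$, we have $(a^{p/2}-c^{p/2})^2\lesssim(a-c)(a^{p-1}-c^{p-1})$. By the symmetry of $\cL_s$, this implies
\[
 \kappa\langle-\cL_sG_s,G_s\rangle\lesssim\kappa\langle-\cL_sg_s,g_s^{p-1}\rangle=-\frac1p\frac d{ds}\|g_s\|_p^p .
\]
Integration in $s$ proves the claim.

Combining this with \eqref{eq:ustar}, \eqref{eq:S} and $\|u^*\|_p<\infty$ gives $\|u^*\|_p\lesssim\kappa^{-2/p}\|f\|_p$. Finally, $P_t\mu_tP_tf(x)$ is the expectation of $u_t(Y_t)$ for $Y_0=x$. Hence
\[
 \Big\|\sup_tP_t\mu_tP_tf\Big\|_p\le\|u^*\|_p\lesssim\kappa^{-2}\|f\|_p .
\]
The multiplier of $P_t\mu_tP_t$ is $(\widehat\mu\,e^{-\kappa b})(\delta_t\xi)\,e^{\kappa b(\delta_0\xi)}$. Let $r(0)\to0$ while keeping the given chain on the path. This proves the estimate for $0\le f\in C_c^\infty$, and the general case follows by positivity and density.
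\end{proof}

\subsection{Removal of the smoothing}

The two propositions can now be combined.

\begin{proof}[Proof of Theorem~\ref{thm:main}(ii)]
By part (i), we may assume $p<2$. Let $L$ and $p_0$ be given by Lemma~\ref{lem:extra} for $q=p$. For $j\ge0$, put $\kappa_j=2^{-j}/L$ and
\[
 M_j=\widehat\mu\,\big(1-(1-e^{-\kappa_jb})^L\big)=\sum_{k=1}^L(-1)^{k+1}\binom Lk\widehat\mu\,e^{-k\kappa_jb}.
\]
Proposition~\ref{prop:Lp} gives $\|M_j\|_{*,p_0}+\|M_j\|_{*,p}\lesssim_p4^j$. The partial derivatives of $(1-e^{-\kappa_jb})^L$ up to order three are $\lesssim_L\kappa_j^L(1+b)^L$. Hence Lemma~\ref{lem:fourier} and Corollary~\ref{cor:L2} yield $\|\widehat\mu-M_j\|_{*,2}\lesssim_L2^{-jL}$. Lemma~\ref{lem:extra} now shows that $\|\widehat\mu\|_{*,p}\lesssim_p1$.
\end{proof}

\section{Nested ellipsoids}

This section proves Theorem~\ref{thm:ell} and Corollary~\ref{cor:TL}. A finite nested family of ellipsoids corresponds to matrices $\Sigma_1\le\dots\le\Sigma_N$, or to quadratic forms $a_n(\xi)=\Sigma_n\xi\cdot\xi$. If convolution with a radial measure has multiplier $F(|\xi|^2)$, then convolution with its image under $\Sigma_n^{1/2}$ is $F(a_n(D))$.

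\subsection{High dimensions}

The first lemma is Rota's argument \cite{Ro}.

\begin{lemma}\label{lem:rota}
For $p,q\in(1,\infty)$, the operator $f\mapsto\max_n|e^{-a_n(D)}f|$ has norm $\lesssim_{p,q}1$ on $L^p(\ell^q)$.
\end{lemma}

\begin{proof}
Put $\Sigma_0=0$, and let $Z_n$ be independent centered Gaussian vectors with covariances $\Sigma_n-\Sigma_{n-1}$. Under $dx\otimes\PP$, let $Y_n=x+Z_1+\dots+Z_n$. For fixed $Y_N$, the sequence $e^{-a_n(D)/2}f(Y_n)$ is a reverse martingale, equal to $f(Y_0)$ at $n=0$. Its expectation for $Y_0=x$ is $e^{-a_n(D)}f(x)$. The claim follows because Doob's maximal operator is bounded on $L^p(\ell^q)$ with a constant depending only on $p,q$; see \cite[Theorem~3.2.7]{HNVW}.
\end{proof}

\begin{proposition}\label{prop:high}
For $p,q\in(1,\infty)$, there is $d_0=d_0(p,q)$ such that $f\mapsto\max_{E\in\cE}|S_Ef|$ has norm $\lesssim_{p,q}1$ on $L^p(\ell^q)$ for all $d\ge d_0$ and all finite nested families $\cE$.
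\end{proposition}

\begin{proof}
Let $L$ be given by Lemma~\ref{lem:extra}. Constants may depend on $p,q$. Let $\sigma_t$ be the uniform distribution on the sphere of radius $e^t\sqrt d$. After rescaling $\cE$, we may work with $\sigma_0$ in place of $\sigma$. Choose $\psi\in C_c^\infty(-1,1)$ with integral one and vanishing moments of orders $1,\dots,L-1$, and put
\[
 \nu_j=\int2^j\psi(2^jt)\,\sigma_t\,dt .
\]
Let $Z$ be a standard Gaussian vector, and let $\gamma_t$ be the law of $e^tZ$. Then $\gamma_t=\E\sigma_{t+\zeta}$, where $\zeta=\log(|Z|/\sqrt d)$, and $\PP(|\zeta|\le1)\gtrsim1$. Thus, as in \cite{SS},
\[
 |\nu_j|\lesssim2^j\int_{-1}^1\sigma_t\,dt\lesssim2^j\int_{-2}^2\gamma_t\,dt .
\]
By Lemma~\ref{lem:rota}, the maximal operator of $\nu_j$ has norm $\lesssim2^j$ on $L^{p_0}(\ell^{q_0})$ and on $L^p(\ell^q)$. It remains to bound the maximal operator of $\sigma_0-\nu_j$ on $L^2$ by a multiple of $2^{-jL}$.

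A one-dimensional marginal of $\sigma_0$ has the even density $c_d(1-x^2/d)_+^{(d-3)/2}$, with $c_d\asymp1$. For $d$ large in terms of $L$, its derivatives of order at most $L+2$ are $\lesssim e^{-x^2/8}$. Writing $\widehat{\sigma_0}(\xi)=F(|\xi|^2)$, we get
\[
 |(a\partial_a)^kF(a)|\lesssim\min\{a,a^{-1/2}\},\qquad1\le k\le L+1.
\]
By Taylor's formula in $t$, the multiplier $F_j(|\xi|^2)$ of $\sigma_0-\nu_j$ satisfies
\[
 |F_j(a)|+|aF_j'(a)|\lesssim2^{-jL}\min\{a,a^{-1/2}\}.
\]
A smooth partition of unity gives $F_j=\sum_{l\ge0}F_{j,l}$, where $F_{j,l}$ vanishes at $0$ and for $a\ge4^{l+1}$, and has Lipschitz constant $\lesssim2^{-jL-l}4^{-l}$.

Let $\widehat f$ have compact support. Insert further positive semidefinite forms, so that $a_0=0$ and $a_n(\xi)-a_{n-1}(\xi)=(w_n\cdot\xi)^2$ with $|w_n\cdot\xi|\le1/2$ on $\supp\widehat f$. For $z_n=2^{-l}w_n$, we then have $p_n\asymp4^{-l}(a_n-a_{n-1})$ and $\rho_n\le4^{-l}a_n$ there. Corollary~\ref{cor:slow}(ii) gives
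\[
 \Big\|\max_n|F_{j,l}(a_n(D))f|\Big\|_2\lesssim2^{-jL-l}\|f\|_2 .
\]
Summing over $l$ and applying Lemma~\ref{lem:extra} completes the proof.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}(i)]
Let $q<\infty$. The average over $E$ equals $d\int_0^1S_{tE}\,t^{d-1}\,dt$, so for $d\ge d_0$ the claim follows from Proposition~\ref{prop:high}. For $d<d_0$, the normalized indicator of the unit ball is bounded by a constant depending on $d_0$ times a Gaussian, and Lemma~\ref{lem:rota} applies. The case $q=\infty$ follows from the scalar case, since $\sup_k\cM_\cE f_k\le\cM_\cE(\sup_k|f_k|)$.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:TL}]
The function $f*\varphi_j$ is continuous and $A^k\Omega$ shrinks to $\{0\}$ as $k\to-\infty$, so $|f*\varphi_j|\le\varphi^\sharp_{j,\beta}f$. The upper bound is Theorem~\ref{thm:ell}(i) with exponents $p\beta,q\beta>1$.
\end{proof}

\subsection{The sharp range for spherical means}

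In this subsection, constants may depend on $d$, but not on the ellipsoids. By Theorem~\ref{thm:ell}(i) and a dyadic decomposition,
\begin{equation}\label{eq:tail}
 \Big\|\max_n\int_{\R^d}\frac{|f(\cdot+\Sigma_n^{1/2}y)|}{(1+|y|)^{d+1}}\,dy\Big\|_p\lesssim_p\|f\|_p,\qquad p>1 .
\end{equation}

\begin{lemma}\label{lem:fixed}
Let $\lambda\ge2$. Let $F$ be smooth and supported in $[1/4,4]$, with $|F^{(j)}|\le\lambda^j$ for $0\le j\le d+2$. For positive definite quadratic forms $a_1\le\dots\le a_N$,
\[
 \Big\|\max_t|F(a_t(D))f|\Big\|_2\lesssim\lambda^{1/2}(\log\lambda)^{d/2}\|f\|_2 .
\]
\end{lemma}

\begin{proof}
Call the sequence \emph{$k$-stable} if $\det(a_N|_U)\le2^k\det(a_1|_U)$ for some subspace $U$ of dimension $k$. Then $a_1\le a_t\le2^ka_1$ on $U$. Every sequence is $0$-stable. By downward induction on $k$, we prove the bound $\lambda^{1/2}(\log\lambda)^{(d-k)/2}$ for $k$-stable sequences.

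\step1 Let $k=d$. We may assume $a_1(\xi)=|\xi|^2$. Interpolate the forms linearly and parametrize them by their trace. The parameter interval has length $\lesssim1$, and $|\partial_tF(a_t(\xi))|\lesssim\lambda$. For $G_t=F(a_t(D))f$, the function $\sup_t|G_t|^2$ is at most the initial value of $|G_t|^2$ plus $2\int|G_t||\partial_tG_t|\,dt$. Plancherel's theorem gives the bound $\lambda^{1/2}$.

\step2 Let $k<d$. Choose coordinates $\xi=(\zeta,\eta)\in\R^k\times\R^{d-k}$ such that $U=\R^k\times\{0\}$ and $a_1(\xi)=|\xi|^2$. Completing the square, write
\[
 a_t(\zeta,\eta)=q_t(\zeta+\ell_t\eta)+a_t'(\eta),\qquad q_t=a_t|_U,\quad a_t'(\eta)=\min_\zeta a_t(\zeta,\eta).
\]
The forms $a'_t$ increase with $t$, and
\begin{equation}\label{eq:ell}
 |\ell_t\eta|^2\le a_1(-\ell_t\eta,\eta)\le a_t(-\ell_t\eta,\eta)=a_t'(\eta).
\end{equation}
Let $t_1=1$, and let $t_{n+1}$ be the first index $t$ with $a'_t\ge2a'_{t_n}$ as forms. If there is none, put $t_{n+1}=N+1$ and stop. Write $J_n=[t_n,t_{n+1})$ and $c_n=a'_{t_{n+1}-1}$. There is $\eta_0$ with $c_n(\eta_0)<2a'_{t_n}(\eta_0)$. The determinant of $a_t$ on $U\oplus\R(0,\eta_0)$ is $a_t'(\eta_0)\det q_t$, so $(a_t)_{t\in J_n}$ is $(k+1)$-stable.

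Put $\Lambda=\lambda^{2d+4}$ and $\chi_n(\eta)=\chi(\Lambda c_n(\eta))$, where $\chi$ is smooth, equals $1$ on $[0,1]$ and vanishes on $[2,\infty)$. For $t\in J_n$, split
\begin{equation}\label{eq:three}
 F(a_t)=F(a_t)(1-\chi_n)+F(q_t(\zeta))\chi_n+\big(F(a_t)-F(q_t(\zeta))\big)\chi_n .
\end{equation}

\step3 The first term in \eqref{eq:three} is supported where $a'_{t_n}(\eta)\le4$ and $c_n(\eta)\ge1/\Lambda$. Since $c_n\le a'_{t_{n+1}}$ and the forms $a'_{t_n}$ at least double, each $\eta$ satisfies these conditions for $\lesssim\log\lambda$ values of $n$. Apply the induction hypothesis on each $J_n$ and sum the squares over $n$. This gives the required bound for the first term.

The second term is bounded by $\lambda^{1/2}$, by Step~1 in $\R^k$ and \eqref{eq:tail} in $\R^{d-k}$. It vanishes if $k=0$.

For the third term, change the variable $\eta$ linearly so that $\Lambda c_n(\eta)=|\eta|^2$. The term is then supported in $\{|\zeta|\le2,\ |\eta|\le2\}$. By \eqref{eq:ell}, the quadratic form $a_t(\xi)-q_t(\zeta)$ has coefficients $\lesssim\Lambda^{-1/2}$. So the derivatives of the third term up to order $d+1$ are $\lesssim\lambda^{d+2}\Lambda^{-1/2}=1$, and its kernel is $\lesssim(1+|y|)^{-d-1}$ in the dual coordinates. The forms $|\zeta|^2+\Lambda c_n(\eta)$ increase with $n$, so \eqref{eq:tail} bounds the maximal operator of this term by a constant.
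\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:ell}(ii)]
By interpolation with $L^\infty$, we may assume $p\le2$. Proposition~\ref{prop:high} covers all but finitely many dimensions, so fix $d\ge3$ with $p>d/(d-1)$.

Let $\widehat\sigma=\sum_{j\ge0}m_j$ be a smooth radial dyadic decomposition. The standard estimates for the sphere \cite[Section~6.5]{Gra} show that the kernel of $m_j$ is $\lesssim2^j(1+|y|)^{-d-1}$. They also show, for $j\ge1$, that $m_j(\xi)=C2^{-j(d-1)/2}F_j(4^{-j}|\xi|^2)$ with $F_j$ as in Lemma~\ref{lem:fixed} for $\lambda=2^j$. Hence the maximal operator of $m_j$ has norm $\lesssim_{p_0}2^j$ on $L^{p_0}$ for every $p_0>1$, by \eqref{eq:tail}, and norm $\lesssim(1+j)^{d/2}2^{-j(d-2)/2}$ on $L^2$. As $p_0\to1$, the exponent of $2^j$ in the interpolated bound on $L^p$ tends to $1-d(1-1/p)<0$. Thus the pieces are summable.
\end{proof}

\section{General symmetric convex bodies}

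This section constructs bodies whose marginals approximate a line segment. Anisotropic dilations turn that segment into linearly independent directions.

\begin{proof}[Proof of Theorem~\ref{thm:counter}]
Let $k\ge2$, $B=\diag(1,\dots,k)$, $v=(1,\dots,1)\in\R^k$ and $Q=[-1,1]^k$. The function $\phi(x)=2-k^{-1/2}\dist(x,\R v)$ is even and concave, with values in $[1,2]$ on $Q$. For $n\in\N$, define the symmetric convex body and the diagonal matrix
\[
 K=\{(x,y)\in Q\times\R^n:|y|\le\phi(x)\},\qquad A=e^B\oplus e^kI_n .
\]
For $x\in Q$, the function $s\mapsto\log\phi(e^{-sB}x)$ is $k$-Lipschitz on $[0,\infty)$. Thus $\phi(e^{-sB}x)\ge e^{-ks}\phi(x)$, which means that $A^{-s}K\subset K$ for $s\ge0$.

The $x$-marginal $\mu_n$ of the uniform distribution on $K$ has density proportional to $\phi^n\one_Q$. As $n\to\infty$, it concentrates near the segment $[-1,1]v$. Its density is constant in the direction $v$ inside $Q$, so $\mu_n$ converges weakly to the uniform distribution on that segment.

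Suppose that the maximal operator of $\{A^jK\}$ has norm at most $C$ on $L^p(\R^{k+n})$ for all $k,n$. Let $f$ be the indicator of a bounded open subset of $\R^k$. Testing on $f(x)\one_{\{|y|\le R\}}$ and letting $R\to\infty$ gives
\[
 \Big\|\max_{1\le j\le k}\int f(\cdot+e^{jB}x)\,d\mu_n(x)\Big\|_p\le C\|f\|_p .
\]
By weak convergence and Fatou's lemma, it follows with $w_j=e^{jB}v$ that
\[
 \Big\|\max_{1\le j\le k}\frac12\int_{-1}^1f(\cdot+tw_j)\,dt\Big\|_p\le C\|f\|_p .
\]
The vectors $w_1,\dots,w_k$ form a basis, by the Vandermonde determinant. In the coordinates of this basis, take $f=\one_{(0,1)^k}$. The $j$-th average is at least $1/4$ where $x_j\in(1,3/2)$ and all other coordinates lie in $(0,1)$. These $k$ sets are disjoint, and each has half the measure of the cube. Therefore $C\ge\frac14(k/2)^{1/p}$, which is false for large $k$.
\end{proof}

\begin{thebibliography}{99}

\bibitem{B1} J.~Bourgain, \emph{On high dimensional maximal functions associated to convex bodies}, Amer. J. Math. 108 (1986), 1467--1476.

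\bibitem{B2} J.~Bourgain, \emph{On the $L^p$-bounds for maximal functions associated to convex bodies in $\R^n$}, Israel J. Math. 54 (1986), 257--265.

\bibitem{B3} J.~Bourgain, \emph{On the Hardy-Littlewood maximal function for the cube}, Israel J. Math. 203 (2014), 275--293.

\bibitem{Bow} M.~Bownik, \emph{Anisotropic Hardy spaces and wavelets}, Mem. Amer. Math. Soc. 164 (2003), no.~781.

\bibitem{BH} M.~Bownik and K.-P.~Ho, \emph{Atomic and molecular decompositions of anisotropic Triebel-Lizorkin spaces}, Trans. Amer. Math. Soc. 358 (2006), 1469--1510.

\bibitem{BGVV} S.~Brazitikos, A.~Giannopoulos, P.~Valettas and B.-H.~Vritsiou, \emph{Geometry of isotropic convex bodies}, Amer. Math. Soc., 2014.

\bibitem{CT} A.~P.~Calder\'on and A.~Torchinsky, \emph{Parabolic maximal functions associated with a distribution}, Adv. Math. 16 (1975), 1--64.

\bibitem{Ca} A.~Carbery, \emph{An almost-orthogonality principle with applications to maximal functions associated to convex bodies}, Bull. Amer. Math. Soc. 14 (1986), 269--273.

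\bibitem{DK} L.~Deleaval and C.~Kriegler, \emph{Dimension free bounds for the vector-valued Hardy-Littlewood maximal operator}, arXiv:1703.08327.

\bibitem{Gra} L.~Grafakos, \emph{Classical Fourier analysis}, 3rd ed., Springer, 2014.

\bibitem{Gre} A.~Greenleaf, \emph{Principal curvature and harmonic analysis}, Indiana Univ. Math. J. 30 (1981), 519--537.

\bibitem{HZ} J.~Hickman and J.~Zahl, \emph{Improved $L^p$ bounds for the strong spherical maximal operator}, arXiv:2502.02795.

\bibitem{HNVW} T.~Hyt\"onen, J.~van Neerven, M.~Veraar and L.~Weis, \emph{Analysis in Banach spaces, Vol.~I}, Springer, 2016.

\bibitem{KVV} S.~Koppensteiner, J.~T.~van Velthoven and F.~Voigtlaender, \emph{Anisotropic Triebel-Lizorkin spaces and wavelet coefficient decay over one-parameter dilation groups, I}, Monatsh. Math. 201 (2023).

\bibitem{Le} D.~L\'epingle, \emph{La variation d'ordre $p$ des semi-martingales}, Z. Wahrsch. Verw. Gebiete 36 (1976), 295--316.

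\bibitem{LZ} T.~J.~Lyons and W.~Zheng, \emph{A crossing estimate for the canonical process on a Dirichlet space and a tightness result}, Ast\'erisque 157--158 (1988), 249--271.

\bibitem{MNSW} M.~Mirek, J.~Niksi\'nski, T.~Z.~Szarek and B.~Wr\'obel, \emph{Dimension-free bounds for Hardy-Littlewood maximal functions over unconditional convex bodies}, arXiv:2612.25621.

\bibitem{Mu} D.~M\"uller, \emph{A geometric bound for maximal functions associated to convex bodies}, Pacific J. Math. 142 (1990), 297--312.

\bibitem{Ro} G.-C.~Rota, \emph{An ``Alternierende Verfahren'' for general positive operators}, Bull. Amer. Math. Soc. 68 (1962), 95--102.

\bibitem{St70} E.~M.~Stein, \emph{Topics in harmonic analysis related to the Littlewood-Paley theory}, Princeton Univ. Press, 1970.

\bibitem{St76} E.~M.~Stein, \emph{Maximal functions. I. Spherical means}, Proc. Nat. Acad. Sci. U.S.A. 73 (1976), 2174--2175.

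\bibitem{St82} E.~M.~Stein, \emph{The development of square functions in the work of A.~Zygmund}, Bull. Amer. Math. Soc. 7 (1982), 359--376.

\bibitem{SS} E.~M.~Stein and J.-O.~Str\"omberg, \emph{Behavior of maximal functions in $\R^n$ for large $n$}, Ark. Mat. 21 (1983), 259--269.

\bibitem{SW} E.~M.~Stein and S.~Wainger, \emph{Problems in harmonic analysis related to curvature}, Bull. Amer. Math. Soc. 84 (1978), 1239--1295.

\bibitem{WN1} P.~Wang and X.~Nie, \emph{Dimension-free estimates for Hardy-Littlewood maximal functions with mixed homogeneities}, J. Math. Inequal. 17 (2023), 799--815.

\bibitem{WN2} P.~Wang and X.~Nie, \emph{Dimension-free estimates for maximal functions with nonisotropic dilations}, Potential Anal. (2024).

\end{thebibliography}

\end{document}
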